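\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate,a4wide}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\pd}{\mathbf{P}^2}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\geom}{\mathbin{\dot\wedge}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\br}[1]{\left\langle #1\right\rangle}
\newcommand{\sep}{\medskip\begin{center}$\diamond$\end{center}\medskip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
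\renewcommand{\thetheo}{\Alph{theo}}
\numberwithin{equation}{section}

\title[Entropy of maps with small topological degree]{Rational surface maps with small topological degree: entropy and maximal measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every rational self-map of a complex projective surface with dynamical degrees $\la_2<\la_1$ has topological entropy $\log\la_1$, and that this value is approached by horseshoes. No stability, energy or integrability assumption is made. The value need not be attained: we exhibit algebraically stable cubic maps of the plane with no measure of maximal entropy, which disproves a conjecture of Guedj. For birational maps, on the other hand, we show that a measure of maximal entropy always exists.
\end{abstract}

\maketitle

\section*{Introduction}

Diller, Dujardin and Guedj \cite{DDG1,DDG2,DDG3} developed the ergodic theory of rational surface maps with small topological degree under two hypotheses, one algebraic and one potential-theoretic. In this article we examine what happens when both are dropped. The formula for the topological entropy survives. The measure of maximal entropy survives for invertible maps, but not in general.

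\medskip

Here is the setting. Let $(X,\omega)$ be a smooth connected complex projective surface with a K\"ahler form, and let $f:X\dashrightarrow X$ be a dominant rational map, with indeterminacy set $I^+$ and critical set $C_f$. Let $\la_2$ be the topological degree of $f$, and let $\la_1=\lim(\int (f^n)^*\omega\wedge\omega)^{1/n}$. We always assume that $f$ has \emph{small topological degree}:
$$\la_2<\la_1.$$
Then $\htop(f)\le\log\la_1$ by \cite{Gr1,DS}. Guedj conjectured \cite[Conjecture 3.2]{G2} that there is a unique invariant measure of entropy $\log \la_1$, which is mixing and hyperbolic and describes the distribution of saddle points. He had proved the analogous statement for $\la_2>\la_1$ in \cite{G1}. The two hypotheses of \cite{DDG3} are the following.

\medskip
\noindent{\bf Algebraic stability (H1).} We have $(f^n)^*=(f^*)^n$ on $H^{1,1}(X)$ for all $n$. This yields invariant currents $T^+$ and $T^-$, which up to normalization are the limits of $\la_1^{-n}(f^n)^*\omega$ and $\la_1^{-n}(f^n)_*\omega$.

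\medskip
\noindent{\bf Finite energy (H2).} The potentials of $T^\pm$ have finite dynamical energy in the sense of \cite{DDG2}. This gives a meaning to $\mu=T^+\wedge T^-$.
\medskip

The main theorem of \cite{DDG3} says that under (H1) and (H2) the measure $\mu$ has entropy $\log\la_1$, that it expands and contracts at rates at least $\frac12\log\la_1$ and $\frac12\log(\la_1/\la_2)$, and that its natural extension has local product structure. It extends results on birational maps due to Bedford, Lyubich and Smillie \cite{BLS}, Cantat \cite{Ca}, Bedford and Diller \cite{BD} and Dujardin \cite{Du2}.

Neither hypothesis is automatic. There are maps that satisfy (H1) in no birational model \cite{BDJ}, and birational maps that violate the energy condition of \cite{BD}, see \cite{Fa,Bu}. Later work has reached further classes: generic maps \cite{DV,V}, birational maps defined over number fields \cite{JR}, and many toric maps without a stable model \cite{DR}. Luo and Zhou \cite{LZ} recently proved that, under (H1), at most one measure of entropy $\log\la_1$ integrates $\log\dist(\cdot,I^+\cup C_f)$, and that periodic points equidistribute towards it if it exists. As far as we know, it was not even known that every birational map with $\la_1>1$ has positive entropy.

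\sep

Our first result says that, up to an arbitrarily small error, the conclusions of \cite{DDG3} hold for every map.

\begin{theo}\label{thm:A}
Let $f$ be any rational self-map of a projective surface with small topological degree. Then
$$\htop(f)=\log\la_1.$$
More precisely, let $Z$ be a curve containing $I^+\cup C_f$ and let $0<\e<\log(\la_1/\la_2)$. There is a compact invariant hyperbolic set of saddle type in $X\setminus Z$, carrying an ergodic measure $\mu_\e$ such that:
\begin{enumerate}[i.]
\item the entropy $h$ of $\mu_\e$ is at least $\log\la_1-\e$;
\item its Lyapunov exponents satisfy $\chi^+\ge\frac12 h$ and $\chi^-\le-\frac12(h-\log\la_2)$;
\item its natural extension has local product structure.
\end{enumerate}
\end{theo}

With \cite{G1}, this gives $\htop(f)=\log\max(\la_1,\la_2)$ for all dominant rational surface maps with $\la_1\neq\la_2$. It also gives the growth rate of periodic points.

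\begin{coro}\label{cor:B}
Let $s_n$ be the number of saddle fixed points of $f^n$ whose orbit avoids $I^+\cup C_f$. Then $\limsup\frac1n\log s_n=\log\la_1$.
\end{coro}

For birational maps, Li \cite{Li} has obtained the exact asymptotics of the number of isolated periodic points by arithmetic methods.

It is natural to ask whether one can take $\e=0$. The answer is no, even under (H1). Let
$$F(x,y)=\left(\frac{x^2}{y}-\frac yx,\ x+\frac yx\right),\qquad f_t=R_t\circ F,\qquad R_t=\begin{pmatrix}\cos t&-\sin t\\ \sin t&\cos t\end{pmatrix}.$$

\begin{theo}\label{thm:C}
For $t$ in a dense $G_\delta$ subset of $\R$, the map $f_t$ is algebraically stable on $\pd$, with $\la_1=3$, $\la_2=2$ and $\htop(f_t)=\log3$, and every invariant probability measure has entropy strictly less than $\log 3$.
\end{theo}

So the existence part of Guedj's conjecture is false, and (H2) cannot be removed from the main theorem of \cite{DDG3}. A change of birational model does not help (see \S\ref{subs:conv}). For these maps $T^-$ is the current of integration on the line at infinity.

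This phenomenon requires $\la_2>1$.

\begin{theo}\label{thm:D}
Every birational self-map of a projective surface with $\la_1>1$ has a Bernoulli measure of maximal entropy $\log\la_1$.

More precisely, if $X$ is rational and $f$ satisfies (H1), then the geometric intersection $T^+\geom T^-$ is nonzero. Once normalized, it is a mixing measure of entropy $\log\la_1$ with local product structure, and almost every point has tangent vectors $e^u,e^s$ such that
$$\liminf\tfrac1n\log|df^n(e^u)|\ge\tfrac12\log\la_1,\qquad \limsup\tfrac1n\log|df^n(e^s)|\le-\tfrac12\log\la_1$$
along a set of integers of density $1$.
\end{theo}

Dujardin \cite{Du2} proved that these properties follow from $T^+\geom T^-\ne0$. He verified this under the Bedford--Diller condition and raised the problem of dispensing with that condition. Our contribution is that the nonvanishing always holds.

\medskip

Some questions remain open. We do not prove that the measure in Theorem \ref{thm:D} is unique, nor that saddle points equidistribute towards it. Nor do we characterize the non-invertible maps that have a measure of maximal entropy.

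\sep

The paper is organized as follows. In \S\ref{sec:prelim} we collect the results that we use from smooth ergodic theory. The proof of Theorem \ref{thm:A} is outlined in \S\ref{sec:outline} and carried out in \S\ref{sec:lemmas} and \S\ref{sec:growth}. Theorem \ref{thm:C} is proved in \S\ref{sec:example} and Theorem \ref{thm:D} in \S\ref{sec:birat}.

\section{Preliminaries on entropy and horseshoes}\label{sec:prelim}

\subsection{Conventions and two quoted theorems.}\label{subs:conv}
We normalize $\int\omega^2=1$ and write $\la=\la_1$, $\deg g=\int g^*\omega\wedge\omega$, $dd^c=\frac i\pi\partial\bar\partial$ and $\omega_\phi=\omega+dd^c\phi$. Topological entropy is defined with $(n,r)$-separated sets of points whose forward orbits avoid $I^+$. Invariant measures are probability measures giving no mass to $I^+$.

A non-atomic ergodic measure that charges a curve is carried by a cycle of curves, by recurrence. The degree of $f^k$ on an invariant curve is at most $\la_2^k$, so such a measure has entropy at most $\log\la_2$. Hence ergodic measures of entropy $\log\la$ charge no curve, and their existence does not depend on the birational model.

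\begin{thm}[Boucksom, Favre, Jonsson \cite{BFJ}]\label{thm:bfj}
If $\la^2>\la_2$, there is $c>0$ such that $\deg f^n=c\la^n+O(\la_2^{n/2})$.
\end{thm}

\begin{thm}[De Th\'elin \cite{dT}]\label{thm:dt}
An ergodic measure that integrates $\log\dist(\cdot,I^+\cup C_f)$ and has entropy $h>\log\la_2$ has exponents $\chi^+\geq \frac12h$ and $\chi^-\le-\frac12(h-\log\la_2)$.
\end{thm}

\subsection{From volume growth to entropy.}
If $g$ is holomorphic near a compact set $K\subset X$, we put $K_n=\{x:\ g^j(x)\in K\text{ for }0\le j\le n\}$.

\begin{lem}\label{lem:yomdin}
Suppose that $\int_{K_n}(g^n)^*\omega\wedge\omega\ge c\kappa^n$ for all $n$, with $c>0$. Then for each $\delta>0$, $g$ has an ergodic measure supported in $K$ with entropy at least $\log\kappa-2\delta$.
\end{lem}

\begin{proof}
Embed $X$ smoothly in a sphere, and choose a $C^\infty$ self-map $\tilde g$ of the sphere that agrees with $g$ on a neighborhood of $K$ in $X$. Yomdin's theorem \cite{Y,Gr2} provides $r>0$ with the following property. If a disk ranges in a $C^\infty$-bounded family, the image under $\tilde g^n$ of its intersection with a Bowen ball of length $n$ and radius $r$ has area $O(e^{\delta n})$, uniformly and counting multiplicity.

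Locally, $\omega$ is dominated by a multiple of an average of coordinate disks. So each Bowen ball contributes $O(e^{\delta n})$ to the integral, and $K_n$ contains an $(n,r)$-separated set with at least $c'e^{-\delta n}\kappa^n$ points. Misiurewicz's construction \cite[\S4.5]{KH} turns these sets into an invariant measure of entropy at least $\log\kappa-\delta$, supported in $K$. Take a suitable ergodic component.
\end{proof}

\subsection{Branches and horseshoes.}\label{subs:branches}
A \emph{box} is an open set $B\subset X$ with holomorphic coordinates $(z,w)$ identifying it with $\D^2$. A \emph{branch} of $g$ in $B$ is a holomorphic map $(a,b):\D^2\to\D_{1/2}^2$ such that, for all $(z',w)\in\D^2$, the map $g$ is a local biholomorphism at $(a(z',w),w)$ and
$$g\big(a(z',w),w\big)=\big(z',b(z',w)\big).$$
The points $(a(z',w),w)$ form the \emph{domain} of the branch, and their images form its \emph{range}. This is a H\'enon-like, or crossed, mapping of degree one. The following facts are standard consequences of the Schwarz lemma \cite{HO}.
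\begin{itemize}
\item[-] A branch maps the part of a horizontal graph $\{w=h(z)\}$ lying in its domain onto a horizontal graph.
\item[-] The composition of $k$ branches is a branch of $g^k$, whose range has vertical thickness $O(2^{-k})$.
\item[-] Given $m$ branches with disjoint domains, each bi-infinite word is the itinerary of exactly one full orbit. These orbits fill a compact hyperbolic set of saddle type, a \emph{horseshoe}, whose space of histories is the full shift on $m$ symbols.
\end{itemize}

The next statement is Katok's horseshoe theorem \cite{Ka}; see \cite{dTN} for meromorphic maps.

\begin{thm}\label{thm:katok}
Let $Z\supset I^+\cup C_f$ be a curve and $\nu$ an ergodic measure with compact support in $X\setminus Z$, entropy $h>0$ and exponents $\chi^+>0>\chi^-$. For each $\delta>0$ there are $q\geq1$ and a box in which $f^q$ has at least $e^{q(h-\delta)}$ branches with disjoint domains. The first $q$ iterates of these domains avoid $Z$.
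\end{thm}

We recall why it takes this form. Use Lyapunov charts of diameter less than $r/2$, with $r$ small. Let $\hat P$ be a small Pesin set of positive measure in the natural extension, with a common chart $B$. For large $q$, each point of $\hat P\cap\hat f^{-q}\hat P$ gives a branch of $f^q$ in $B$ that follows the charts along its orbit \cite[\S9, Steps 1 and 2]{DDG3}. For infinitely many $q$ this set has measure bounded from below. By Katok's entropy formula its projection to $X$ then contains $e^{q(h-\delta)}$ points that are $(q,r)$-separated, and these give disjoint domains.

\section{Outline of the proof of Theorem \ref{thm:A}}\label{sec:outline}

By Lemma \ref{lem:yomdin}, it is enough to show that most of the area growth of $g=f^N$ comes from orbits staying in a compact subset of $X\setminus Z$. At each step we therefore multiply by a cut-off $\max(1+w/M,0)$, where $w$ is $\omega$-psh with poles along $Z$ and $M$ is very large. This causes two difficulties.

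First, the truncated currents are not closed, so cohomology no longer computes their mass. We measure the boundary by the Dirichlet energy of the cut-off, in the spirit of Ahlfors' length-area method. The energy already present is multiplied by a bounded factor at each step, whereas area should be multiplied by about $\la^N$. Lemma \ref{lem:cutoff} then shows that cohomological inequalities persist up to small errors. We apply it to an inequality between $\omega$, $g^*\omega$ and $(g^2)^*\omega$, of the kind introduced by Xie \cite{X} to bound dynamical degrees from below.

Second, the area might concentrate precisely on the set $\{w<-M\}$ that we remove. Lemma \ref{lem:domination} shows that this can be prevented by removing another set of the same type one step earlier. This is where $\la_2<\la_1$ is essential. The cut-offs are thus chosen backwards in time. They all come from one compact family of $\omega$-psh functions, so $M$ does not depend on the length of the orbit.

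\section{Two lemmas on quasi-psh functions}\label{sec:lemmas}

\subsection{Cut-offs.}
Let $\Gamma$ be a compact K\"ahler surface and $\omega_0$ a smooth closed semipositive $(1,1)$-form on $\Gamma$. We write
$$\br{\alpha}=\int_\Gamma\alpha\wedge\omega_0,\qquad E(\psi)=\br{d\psi\wedge d^c\psi}.$$
A \emph{weight} is a finite product of quasi-psh functions with values in $[0,1]$. A weight is a difference of bounded quasi-psh functions, so it lies in $W^{1,2}$ and the usual integrations by parts are valid.

\begin{lem}\label{lem:cutoff}
Let $\Theta$ be a smooth closed semipositive $(1,1)$-form, $B$ a semipositive $(1,1)$-form with bounded measurable coefficients, and $u\le0$ a quasi-psh function with $\Theta+dd^cu\ge B$. Let $L>0$ and let $\psi$ be a weight.
\begin{enumerate}[i.]
\item If $\chi=\max(1+u/L,0)$, then $L\,E(\psi\chi)\le4\br{\psi^2\Theta}+10L\,E(\psi)$.
\item If $u\ge-L$ on $\{\psi>0\}$, then $\br{\psi^2B}\le2\br{\psi^2\Theta}+8L\,E(\psi)$.
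\end{enumerate}
\end{lem}

\begin{proof}
Since $\Theta\geq0$, local regularization gives $\Theta+L\,dd^c\chi\ge\mathbf 1_{\{\chi>0\}}B$. Multiply by $\psi^2\chi$ and integrate by parts. With $Q=\br{\psi^2d\chi\wedge d^c\chi}$, we get
$$\br{\psi^2\chi B}\le\br{\psi^2\Theta}-LQ+2L\sqrt{E(\psi)\,Q},$$
and hence
\begin{equation}\label{eq:basic}
\br{\psi^2\chi B}+\tfrac12LQ\le\br{\psi^2\Theta}+2L\,E(\psi).
\end{equation}
Item {\em i.} follows because $E(\psi\chi)\le2E(\psi)+2Q$. For {\em ii.}, use \eqref{eq:basic} with $2L$ in place of $L$; then $\chi\ge\frac12$ on $\{\psi>0\}$.
\end{proof}

\subsection{Dominating a form by a closed current.}
Choose $c_0$ so that the set
$$\cK=\Big\{w\ \omega\text{-psh on }X:\ w\le0,\ \int w\,\omega^2\ge-c_0\Big\}$$
contains every $\omega$-psh function with $\sup w=0$. It is convex, and compact in $L^1$.

The following lemma is a weighted version of the argument by which Popovici \cite{P} proved his bigness criterion, combining duality with a Monge--Amp\`ere equation. The point of the weight $e^{\phi/M}$ is that only bounded potentials occur in the hypothesis.

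\begin{lem}\label{lem:domination}
Let $\beta$ be a smooth semipositive $(1,1)$-form on an open set $O\subset X$, extended by zero. Let $A,M>0$, and assume that $\int\beta\wedge\omega_u\le A$ for every smooth $\omega$-psh function $u$ with $0\le u\le M$. Then there is $\phi\in\cK$ such that
$$e^{\phi/M}\beta\le 2A\,\omega_\phi.$$
\end{lem}

\begin{proof}
Suppose first that $\beta$ is smooth and positive definite on $X$. For $\phi\in\cK$ and $\Omega$ a smooth positive definite $(1,1)$-form, set
$$\Phi(\phi,\Omega)=\int\big(2A\,\omega_\phi-e^{\phi/M}\beta\big)\wedge\Omega.$$
This is continuous and concave in $\phi$, and linear in $\Omega$. By the minimax theorem \cite{S}, it suffices to find for each $\Omega$ some $\phi\in\cK$ with $\Phi(\phi,\Omega)\ge0$.

The Aubin--Yau theorem \cite{Au,Ya} gives a smooth $\phi$ with $\sup\phi=0$, $\omega_\phi>0$ and
$$\omega_\phi^2=c\,e^{\phi/M}\beta\wedge\Omega,\qquad\text{where } c^{-1}=\int e^{\phi/M}\beta\wedge\Omega.$$
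For positive Hermitian $2\times2$ matrices we have $\tr\beta\,\tr\Omega-\tr(\beta\Omega)\le\tr\beta\,\tr\Omega$. In a frame that is orthonormal for $\omega_\phi$, this reads
$$(\omega_\phi\wedge\beta)(\omega_\phi\wedge\Omega)\ge\tfrac12\,\omega_\phi^2\,(\beta\wedge\Omega).$$
Multiply by $e^{\phi/M}$, take square roots and integrate. The Cauchy--Schwarz inequality gives
$$\int e^{\phi/M}\omega_\phi\wedge\beta\ \cdot\int\omega_\phi\wedge\Omega\ \ge\ \frac1{2c}.$$
The function $u=Me^{\phi/M}$ takes values in $[0,M]$ and satisfies $\omega_u\ge e^{\phi/M}\omega_\phi$. So the first factor is at most $A$, and $\Phi(\phi,\Omega)\ge0$.

In general, let $\rho_k$ be test functions increasing to $\mathbf 1_O$, and apply the first case to $\rho_k\beta+\omega/k$ with the constant $A+1/k$. Any cluster value in $\cK$ of the resulting functions has the required property.
\end{proof}

\section{Volume growth away from a curve}\label{sec:growth}

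\begin{pro}\label{prop:growth}
Let $N$ be large enough and $g=f^N$. For every curve $Z'$ containing the indeterminacy set of $g$, there is a compact set $K\subset X\setminus Z'$ such that for all $n$,
$$\int_{K_n}(g^{n+1})^*\omega\wedge\omega\ \ge\ \frac{\deg g}8\left(\frac{\la^N}{10}\right)^n.$$
\end{pro}

\begin{proof}
We write $\omega_j=(g^j)^*\omega$. Constants denoted $C_i$ or $c_i$ are independent of $N$.

\medskip
\noindent{\bf Step 1: a cohomological inequality.}
Let $\Gamma_2\to X$ be a sequence of blow-ups on which $g$ and $g^2$ are holomorphic, and consider the smooth form $R=\omega_1-\la^{-N}\omega_2$ on $\Gamma_2$. We have
\begin{equation}\label{eq:numbers}
\int\omega_1^2=\la_2^N,\qquad\int\omega_1\wedge\omega_2=\la_2^N\deg g,\qquad\int\omega_2^2=\la_2^{2N}.
\end{equation}
With Theorem \ref{thm:bfj}, this gives $\int R^2=O(\la_2^N)$ and $\int R\wedge\omega_0=O(\la_2^{N/2})$. Take $\tau=C_1\la_2^N$ with $C_1$ large. Then both classes $\{\tau\omega_0\pm R\}$ have positive square and positive intersection with the nef class $\{\omega_0\}$, so both are big. Choose quasi-psh functions $v_\pm\le0$ with $\tau\omega_0\pm R+dd^cv_\pm\ge0$.

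The sum $v_++v_-$ is $2\tau\omega_0$-psh, so it descends to $X$. Up to a constant it equals $2\tau w'$, where $w'$ is $\omega$-psh and $\sup w'=0$. Thus $v=v_-$ satisfies
\begin{equation}\label{eq:xie}
\tau\omega_0+\la^{-N}\omega_2+dd^cv\ge\omega_1,\qquad 2\tau w'-\tau M\le v\le0,
\end{equation}
as soon as $M$ is large. We fix $M$ so large that, in addition, for all $w\in\cK$,
\begin{equation}\label{eq:M}
\frac2M\int|w|\,\omega_1\wedge\omega_0\le\frac12\deg g,\qquad\frac2M\int|w\circ g|\,\omega_2\wedge\omega_0\le\la_2^N\deg g.
\end{equation}
This is possible because the lifts of $w$ and $w\circ g$ to $\Gamma_2$ range in bounded subsets of $L^1$.

Let $w''$ be a small multiple of $\log\|s\|$, where $s$ is a section defining $Z'$, normalized so that $w''$ is $\omega$-psh and $\sup w''=0$. We will prove the proposition with $K=\{w''\ge-3M\}$.

\medskip
\noindent{\bf Step 2: choice of the cut-offs.}
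Fix $n$. We define $\phi_j\in\cK$ and
$$w_j=\tfrac13(\phi_j+w'+w'')\in\cK$$
by descending induction, starting from $\phi_n=0$. Suppose that $w_{j+1}$ is known. Let $\beta_j$ be the restriction of $\omega_2$ to the open set where $g$ and $g^2$ are holomorphic and $W:=w_{j+1}\circ g<-M/2$.

Let $u$ be smooth and $\omega$-psh, with $0\le u\le M$. Integrating by parts on $\Gamma_2$ and using $-dd^cW\le\omega_1$, we find
$$\int\beta_j\wedge\omega_u\le\frac2M\int(-W)\,\omega_2\wedge(\omega_0+dd^cu)\le\frac2M\int|W|\,\omega_2\wedge\omega_0+2\int\omega_1\wedge\omega_2.$$
By \eqref{eq:numbers} and \eqref{eq:M}, this is at most $A:=3\la_2^N\deg g$. Lemma \ref{lem:domination} provides $\phi_j\in\cK$ with
\begin{equation}\label{eq:dom}
\omega+dd^c\phi_j\ge\frac1{2A}\,e^{\phi_j/M}\beta_j.
\end{equation}

\medskip
\noindent{\bf Step 3: two recursive inequalities.}
Let $\Gamma\to X$ be a sequence of blow-ups on which the maps $g^j:X\dashrightarrow\Gamma_2$, $0\le j\le n$, become holomorphic. We use the notation of \S\ref{sec:lemmas} on $\Gamma$. The inequalities \eqref{eq:xie} and \eqref{eq:dom} can be pulled back by $g^j$: this is clear off an analytic set, which their right-hand sides do not charge. Put
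$$\chi_j=\max\Big(1+\frac{w_j\circ g^j}M,\,0\Big),\qquad\psi_j=\chi_0\cdots\chi_j,$$
$$m_j=\br{\psi_j^2\,\omega_{j+1}},\qquad b_j=\br{\psi_j^2\,\omega_j}+M\,E(\psi_j).$$
On $\{\psi_j>0\}$, the three functions $\phi_j\circ g^j$, $w'\circ g^j$ and $w''\circ g^j$ are larger than $-3M$. In particular $m_n\le\int_{K_n}\omega_{n+1}\wedge\omega_0$, and it remains to bound $m_n$ from below.

Let $j<n$. Lemma \ref{lem:cutoff}.{\em i.}, applied with $\Theta=\omega_{j+1}$, $B=0$, $u=w_{j+1}\circ g^{j+1}$ and $L=M$, gives
\begin{equation}\label{eq:rec1}
b_{j+1}\le5m_j+10b_j.
\end{equation}
Next, $v\circ g^j\ge-7\tau M$ on $\{\psi_j>0\}$. So Lemma \ref{lem:cutoff}.{\em ii.}, applied to \eqref{eq:xie}, gives
$$m_j\le2\la^{-N}\br{\psi_j^2\,\omega_{j+2}}+56\,\tau\,b_j.$$
Applied to \eqref{eq:dom} with $L=3M$, it gives
$$\br{\psi_j^2\,(g^j)^*\beta_j}\le48\,e^3A\,b_j.$$
Finally, $\chi_{j+1}\ge\frac12$ wherever $w_{j+1}\circ g^{j+1}\ge-M/2$, so
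$$4m_{j+1}\ge\br{\psi_j^2\,\omega_{j+2}}-\br{\psi_j^2\,(g^j)^*\beta_j}.$$
Since $\tau=O(\la_2^N)$ and $A=O(\la_2^N\la^N)$, the last three inequalities yield
\begin{equation}\label{eq:rec2}
m_{j+1}\ge\la^N\Big(\frac18\,m_j-C_2\,\la_2^N\,b_j\Big).
\end{equation}

\medskip
\noindent{\bf Step 4: conclusion.}
By \eqref{eq:M} we have $m_0\ge\frac18\deg g$, and by Lemma \ref{lem:cutoff}.{\em i.} we have $b_0\le5$. So there is $c_1\in(0,\frac1{60}]$ such that
\begin{equation}\label{eq:cone}
m_j\ge c_1\la^Nb_j
\end{equation}
holds for $j=0$. As $\la_2<\la$, we may take $N$ so large that $40\,C_2\la_2^N\le c_1\la^N$ and $c_1\la^N\ge10$. If \eqref{eq:cone} holds for $j$, then \eqref{eq:rec2} gives $m_{j+1}\ge\la^Nm_j/10$ and \eqref{eq:rec1} gives $b_{j+1}\le6m_j$. Hence \eqref{eq:cone} holds for $j+1$. By induction, $m_n\ge(\la^N/10)^nm_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A} and Corollary \ref{cor:B}]
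Let $Z'$ be a curve containing all the points whose $f$-orbit meets $Z$ before time $N$, and apply Proposition \ref{prop:growth}. Since $g^*\omega\le C\omega$ on $K$, Lemma \ref{lem:yomdin} gives an ergodic measure for $g$, supported in $K$, with entropy at least $N\log\la-\log11$. Its average under $f$ is an ergodic measure $\nu$ with compact support in $X\setminus Z$ and
$$h_\nu(f)\ge\log\la-\frac{\log11}N.$$
For large $N$ this exceeds $\log\la-\e/2$, and $\nu$ is hyperbolic by Theorem \ref{thm:dt}.

Theorem \ref{thm:katok} now gives a horseshoe for some $f^q$, on $m\ge e^{q(\log\la-\e)}$ symbols, whose orbit avoids $Z$. Let $\mu_\e$ be the average under $f$ of its balanced Bernoulli measure. This measure is ergodic, has entropy $\frac1q\log m$, and has local product structure in the natural extension. Its exponents are bounded by Theorem \ref{thm:dt}. Together with the upper bound of \cite{DS}, this proves the theorem.

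The horseshoe contains $m^k$ saddle fixed points of $f^{qk}$, so $\limsup\frac1n\log s_n\ge\log\la$. The opposite inequality holds for the number of all isolated periodic points \cite{DNT}.
\end{proof}

\section{Maps without a measure of maximal entropy}\label{sec:example}

In this section $X=\pd$ and $\omega$ is the Fubini--Study form. The use of Liouville rotations on an invariant line to make indeterminacy points recur very fast goes back to Favre \cite{Fa}; see also \cite{Bu}. What is special about $f_t$ is that, in addition, its inverse is a finite correspondence of $\C^2$.

\subsection{Geometry of the family.}
We have $F\circ h=p$, where
$$h(r,s)=(rs,rs^2),\qquad p(r,s)=(r-s,\ rs+s).$$
The map $h$ is birational. The equation $p(r,s)=(x',y')$ is equivalent to
\begin{equation}\label{eq:inverse}
s^2+(x'+1)s-y'=0,\qquad r=x'+s.
\end{equation}
So $p$ is finite of degree $2$, and $\la_2(f_t)=2$. In homogeneous coordinates,
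$$F[x:y:u]=[x^3-y^2u:\ x^2y+y^2u:\ xyu].$$
The indeterminacy points are $[0:0:1]$ and $[0:1:0]$. On the line at infinity $L_\infty$, the map $F$ is the identity, so $f_t$ acts as the rotation $R_t$. The only contracted curves are $\{y=0\}$ and $\{x=0\}$, which $F$ sends to $[1:0:0]$ and $[-1:1:0]$.

Parametrize the real points of $L_\infty$ by their angle modulo $\pi$. The indeterminacy point on $L_\infty$ has angle $\pi/2$. The $n$-th images of the contracted curves have angles $nt$ and $3\pi/4+nt$, until they meet that point. By the usual criterion for algebraic stability \cite{FS}, we obtain:
\begin{itemize}
\item[-] if $t\notin\pi\Q$, then $f_t$ is algebraically stable and $\la_1(f_t)=3$;
\item[-] if $nt\equiv\pi/2$ modulo $\pi$ for some $n\ge1$, then $\deg f_t^m<3^m$ for some $m$.
\end{itemize}
Parameters of the second kind are dense in $\R$.

\subsection{Vanishing of the Green function.}
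For a function $u$ on $\C^2$, let
$$\cP_tu(q)=\sum_{p(\xi)=R_{-t}(q)}u(h(\xi)),$$
where the sum is taken with multiplicities. This is the push-forward by $f_t$. It preserves continuous psh functions, and if $u$ is continuous then $\cP_tu(q)$ is continuous in $(t,q)$.

If $(r_1,s_1)$ and $(r_2,s_2)$ are the solutions of \eqref{eq:inverse}, then $r_1=-1-s_2$. Hence $1+\|h(r_1,s_1)\|\le C(1+|s_2|)(1+|s_1|)^2$, and symmetrically. Also $(1+|s_1|)(1+|s_2|)\le C(1+\|(x',y')\|)$. Since $\cP_t1=2$, it follows that for a large constant $c\geq1$ the function $G=\frac12\log(1+\|\cdot\|^2)+c$ satisfies $\cP_tG\le3G$. Therefore
$$G_{t,n}=3^{-n}\cP_t^nG$$
is a decreasing sequence of positive continuous psh functions.

\begin{lem}\label{lem:baire}
For $t$ in a dense $G_\delta$ subset of $\R\setminus\pi\Q$, the sequence $G_{t,n}$ tends to $0$ locally uniformly.
\end{lem}

\begin{proof}
The set of real $t$ with this property is
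$$\bigcap_j\ \bigcup_n\ \Big\{t:\ \max_{\|q\|\le j}G_{t,n}(q)<1/j\Big\},$$
which is a $G_\delta$. By Baire's theorem, it suffices to show that it contains every $t$ such that $d:=\deg f_t^m<3^m$ for some $m$.

The function $\cP_t^mG$ is continuous, so $dd^c\cP_t^mG$ charges no curve and equals $(f_t^m)_*\omega$ on $\C^2$. This current has mass $d$. As $\cP_t^mG$ has logarithmic growth, it follows that $\cP_t^mG\le d\,G+O(1)$. Choose $d'$ with $\max(d,2^m)<d'<3^m$. For large $c'$ we have $\cP_t^m(G+c')\le d'(G+c')$, and thus $G_{t,mk}\le(d'/3^m)^k(G+c')$.
\end{proof}

For these parameters the currents $3^{-n}(f_t^n)_*\omega$ have mass $1$ and tend to $0$ on $\C^2$. So $T^-=[L_\infty]$.

\subsection{Proof of Theorem \ref{thm:C}.}
Fix $t$ as in Lemma \ref{lem:baire} and drop it from the notation. By Theorem \ref{thm:A}, $\htop(f)=\log3$. By the ergodic decomposition, it suffices to prove that $h_\nu(f)<\log3$ for every ergodic $\nu$. If $\nu$ charges $L_\infty$, it is carried by $L_\infty$ and has zero entropy. So assume that $\nu(\C^2)=1$.

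Choose $\rho$ with $\nu(\{G<\rho-1\})>\frac12$. Let $\theta=2^{-8}$, and choose $m$ such that $(2/3)^m\le\theta$ and $G_m\le\theta/2$ on $\{G\le\rho+1\}$. Put $g=f^m$ and $\omega_j=(g^j)^*\omega$. For $J\subset\{0,\dots,n-1\}$, let
$$U_J=\{q:\ G(g^jq)<\rho\text{ for all }j\in J\}.$$

\begin{lem}\label{lem:gain}
For $0\le i\le k<n$, we have $\int_{U_J}\omega_i\wedge\omega_k\le3^{mn}\,\theta^{\#J-1}$.
\end{lem}

\begin{proof}
Let $\kappa_j=3^m\theta$ if $j\in J$ and $\kappa_j=3^m$ otherwise, and let $\alpha_j=\kappa_1\cdots\kappa_j$. We construct continuous psh functions $u_j$ on $\C^2$ such that
$$0\le u_j\le\alpha_jG,\qquad dd^cu_j\ge(g^j)_*\big(\mathbf 1_{U_{J\cap[1,j]}}\,\omega\big).$$
Start with $u_0=G$. Given $u_{j-1}$, let $v=\cP^mu_{j-1}$, so that $0\le v\le3^m\alpha_{j-1}G_m$. If $j\notin J$, take $u_j=v$. If $j\in J$, then $v\le\alpha_j/2$ on $\{G\le\rho+1\}$, and we take
$$u_j=\max\big(v,\alpha_j(G-\rho)\big)\ \text{ on }\{G\le\rho+1\},\qquad u_j=\alpha_j(G-\rho)\ \text{ elsewhere}.$$
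This function is psh and equals $v$ on $\{G<\rho\}$, so it has the required properties.

Since $u_k\le\alpha_kG$, the mass of $dd^cu_k$ is at most $\alpha_k$. Thus $\int_{U_J}\omega_0\wedge\omega_k\le\kappa_1\cdots\kappa_k$. For general $i$, we forget the conditions at times $j\leq i$ and change variables by $g^i$, which has degree $2^{mi}$. This gives the bound $2^{mi}\kappa_{i+1}\cdots\kappa_k$. As every $\kappa_j$ is at least $2^m$, this is at most $\kappa_1\cdots\kappa_{n-1}$.
\end{proof}

We conclude with Gromov's argument \cite{Gr1}. Let $A_n$ be the set of points $q$ such that $G(g^jq)<\rho-1$ for at least $n/2$ indices $j<n$. Consider the closure of $\{(q,gq,\dots,g^{n-1}q)\}$ in $(\pd)^n$, whose volume form is $\frac12\sum_{i,k}\omega_i\wedge\omega_k$. By Lelong's theorem, balls of radius $r/2$ centered on this surface cut out a volume bounded from below independently of $n$. If $r$ is small, an $(n,r)$-separated subset of $A_n$ gives disjoint such balls, each lying over some $U_J$ with $\#J\ge n/2$. By Lemma \ref{lem:gain}, the cardinality of the subset is at most
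$$C(r)\,2^nn^2\,3^{mn}\theta^{n/2-1}=C'(r)\,n^2\,8^{-n}3^{mn}.$$

Let $\nu'$ be an ergodic component of $\nu$ for $g$ with $\nu'(\{G<\rho-1\})>\frac12$. Then $\nu'(A_n)\to1$ and $h_{\nu'}(g)=m\,h_\nu(f)$. Let $\xi$ be a finite partition all of whose elements but one are compact; such partitions suffice to compute entropy. For small $r$, a Bowen ball of length $n$ and radius $r$ meets at most $2^n$ atoms of $\bigvee_{j<n}g^{-j}\xi$. So $A_n$ is covered by $O(n^24^{-n}3^{mn})$ atoms, and the Shannon--McMillan--Breiman theorem gives $h_{\nu'}(g,\xi)\le m\log3-\log4$. Hence
$$h_\nu(f)\le\log3-\frac{\log4}m<\log 3.\qquad\qed$$

\section{Birational maps}\label{sec:birat}

In this section we prove Theorem \ref{thm:D}. By \cite{DF}, a birational map with $\la>1$ is conjugate to an algebraically stable one, and to an automorphism of a surface of Kodaira dimension zero if $X$ is not rational. The latter case is known \cite{Ca,DDG3}. In view of \S\ref{subs:conv}, we may thus assume that $X$ is rational and that $f$ satisfies (H1). This means that $f^k(I^-)\cap I^+=\emptyset$ for all $k\geq0$, where $I^-$ is the indeterminacy set of $f^{-1}$.

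A disk is \emph{subordinate} to $T^\pm$ if it lies in a leaf of a nonzero uniformly laminar current dominated by $T^\pm$. By \cite[\S4.1]{Du2}, $T^+\geom T^-\ne0$ as soon as a disk subordinate to $T^+$ has an isolated intersection with a disk subordinate to $T^-$. By \cite[Theorem 1]{Du2}, the normalized measure then has all the properties stated in Theorem \ref{thm:D}, including the Bernoulli property. We will find the two disks with the help of a horseshoe.

Passing to an iterate does not change $T^\pm$. So we may assume that the periodic points of $f$ in $I^-$ and those of $f^{-1}$ in $I^+$ are fixed. By the proof of Theorem \ref{thm:A}, we may also assume that $f$ has two branches with disjoint domains in some box $B$.

\subsection{Orbits approach $I^+$ slowly.}
The estimates in this subsection are a variant of the volume estimates of \cite{FS,DF}. Let $Y$ be an ample curve that contains $I^+$ and misses $I^-$. Let $\zeta=-\log\|s_Y\|\ge0$, for a metric of positive curvature. Then $\zeta$ is psh off $Y$, and $|\log\dist(\cdot,I^+)|\le\zeta+O(1)$.

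The fixed points in $I^-$ at which $df$ is nilpotent are attracting. Let $\cN$ be a small open neighborhood of these points such that $f(\cN)\subset\cN$ and $\zeta$ is bounded on $\cN$. Define $J_n$ by $(f^n)^*\omega^2=J_n\,\omega^2$, and let $U_n=\{x:\ f^n(x)\notin\cN\}$. The sets $U_n$ decrease.

\begin{lem}\label{lem:jac}
There is $C_0$ such that, for every $N\ge1$, the function $J_N^{-1/(C_0N)}$ is integrable on $U_N$.
\end{lem}

\begin{proof}
For a divisorial valuation $E$, let $A(E)\geq 1$ be its log discrepancy with respect to $X$, and let $E_j=f^j_*E$. Take a sequence of blow-ups on which $f^N$ is holomorphic and on which the divisors of $\omega^2$ and $(f^N)^*\omega^2$ together have normal crossings. Along a prime divisor $E$, these forms vanish like $|s_E|^{2A(E)-2}$ and $|s_E|^{2A(E_N)-2}$. So it suffices to prove that
$$A(E_N)\le C_0N\,A(E)$$
whenever the center of $E_N$ is not one of the nilpotent fixed points.

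We always have $A(E_{j+1})\le C\,A(E_j)$ for a fixed $C$, as one sees on a resolution of $f$. If the center of $E_{j+1}$ is not a point of $I^-$, then $f^{-1}$ is holomorphic at its generic point and $A(E_{j+1})\le A(E_j)$. Once a center lies in $I^-$, the later centers are its iterates, by (H1). So each point of $I^-$ that is not fixed occurs at most once.

It remains to bound the effect of a stay at a fixed point $a\in I^-$ where $df$ is not nilpotent. There $df$ has rank one. The critical curves through $a$ are contracted to $a$, so they reduce to a single smooth germ $\{x=0\}$, tangent to $\ker df(a)$. The image of $df(a)$ is transverse to this kernel, so $x\circ f$ is a submersion, and therefore equals $x$ times a unit. If $\Jac f$ is $x^l$ times a unit, then $\Jac f^k$ is $x^{kl}$ times a unit. For $E_j$ centered at $a$ we get
$$A(E_{j+k})=A(E_j)+kl\ord_{E_j}(x)\le(1+kl)A(E_j).\qedhere$$
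\end{proof}

Let $Y_n$ be the support of $(f^n)^*Y$. It is a curve of area $O(\la^n)$.

\begin{lem}\label{lem:slow}
For every $\delta>0$ there is $C_\delta$ such that for all $n$ and all $x\notin Y_n$ at which $f^n$ is holomorphic,
$$\zeta(f^nx)\le C_\delta\,e^{\delta n}\Big(1+\log^+\frac1{\dist(x,Y_n)}\Big).$$
\end{lem}

\begin{proof}
Let $\mathbf m$ be a probability measure with $\mathbf m\le D\,\omega^2$, and put $\ell_n=\int_{U_n}\log^+(1/J_n)\,d\mathbf m$. Let $a\ge0$ be a Borel function vanishing on $\cN$. Apply the inequality $t\le e^t$ to $t=a\circ f^n+\log(J_n/D)$ and integrate over $U_n$. Since $f^n$ is birational, this gives
\begin{equation}\label{eq:young}
\int a\circ f^n\,d\mathbf m\le\int e^a\omega^2+\log D+\ell_n.
\end{equation}
By Lemma \ref{lem:jac} we may take $a=(C_0N)^{-1}\mathbf 1_{U_N}\log^+(1/J_N)$. As $J_{n+N}=J_n\cdot J_N\circ f^n$, we obtain
$$\ell_{n+N}\le(1+C_0N)\,\ell_n+C(N)(1+\log D),$$
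with $C(N)$ independent of $\mathbf m$. Since $\ell_0=0$ and $N$ is arbitrary, $\ell_n\le C_\delta\,e^{\delta n}(1+\log D)$ for every $\delta>0$.

Now use \eqref{eq:young} with $a$ a small multiple of $\mathbf 1_{X\setminus\cN}\,\zeta$. It shows that $\int\zeta\circ f^n\,d\mathbf m$ satisfies a bound of the same form. Finally, $\zeta\circ f^n$ is psh off $Y_n$. We conclude by the submean inequality, taking for $\mathbf m$ the normalized volume of a coordinate ball centered at $x$, of radius comparable to $\dist(x,Y_n)$.
\end{proof}

\subsection{The Green current crosses the horseshoe.}
Since $f$ is birational, each branch is a biholomorphism from its domain to its range, and our two branches have disjoint ranges. For $\xi\in\{1,2\}^{\N}$, let $H_{\xi,k}$ be the range of the branch of $f^k$ whose itinerary, read backwards, is given by the first $k$ letters of $\xi$. These ranges decrease to a graph $D_\xi=\{w=h_\xi(z)\}$ with $|h_\xi|\le\frac12$. Let $\mathbf p$ be the balanced Bernoulli measure, and let
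$$S=\int[D_\xi]\,d\mathbf p(\xi).$$
This is a uniformly laminar current in $B$.

The backward orbits of the points of $D_\xi\cap\{|z|\le\frac78\}$ stay in a compact subset of the union of the two ranges, on which $f^{-1}$ is Lipschitz. Hence, if $\xi$ and $\xi'$ first differ at the $k$-th letter, their graphs over $\{|z|\le\frac78\}$ are at distance at least $c^k$, for a fixed $c>0$. So there is $\eta>0$ such that, in this region, the leaves meeting a ball of radius $r$ have $\mathbf p$-measure $O(r^\eta)$. This has two consequences.
\begin{itemize}
\item[-] The potential $v=\int\log|w-h_\xi(z)|\,d\mathbf p(\xi)$ of $S$ is continuous on $\{|z|<\frac78\}$.
\item[-] The restriction $\sigma$ of $S\wedge\omega$ to $\{|z|\le\frac34\}$ gives mass $O(r^{2+\eta})$ to balls of radius $r$.
\end{itemize}
By Lelong's theorem, the $r$-neighborhood of $Y_n$ is covered by $O(\la^nr^{-2})$ balls of radius $2r$, so it has $\sigma$-measure $O(\la^nr^\eta)$. Thus $\int\log^+(1/\dist(\cdot,Y_n))\,d\sigma=O(n)$, and Lemma \ref{lem:slow} gives
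\begin{equation}\label{eq:subexp}
\int\zeta\circ f^n\,d\sigma=O(e^{\delta n})\qquad\text{for every }\delta>0.
\end{equation}

\begin{pro}\label{prop:cross}
The measure $T^+\wedge S$ has positive mass in $\{|z|<\frac34\}$.
\end{pro}

\begin{proof}
Choose smooth representatives $\Omega_\alpha$ of the classes $\alpha\in H^{1,1}(X,\R)$, depending linearly on $\alpha$, with $\Omega_{\{\omega\}}=\omega$. Then $f^*\Omega_\alpha=\Omega_{f^*\alpha}+dd^c\gamma_\alpha$, where $\gamma_\alpha$ is smooth off $I^+$ and $|\gamma_\alpha|\le C\|\alpha\|(1+\zeta)$.

Let $\chi(z)\geq0$ be a test function on $\{|z|<\frac34\}$, equal to $1$ on $\{|z|\le\frac12\}$, and define linear forms
$$\Lambda_n(\alpha)=\int\Big(\int_{D_\xi}\chi\,(f^n)^*\Omega_\alpha\Big)\,d\mathbf p(\xi).$$
By (H1), the set $\bigcup_{j\le n}f^{-j}(I^+)$ is finite, so almost every leaf avoids it. Integrating by parts on the leaves and using \eqref{eq:subexp}, we get
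$$\Lambda_{n+1}(\alpha)=\Lambda_n(f^*\alpha)+O(e^{\delta n}\|\alpha\|).$$
By \cite[Theorem 5.1]{DF}, $\la$ is a simple eigenvalue of $f^*$ and all the others have modulus at most $1$. It follows that for some $c'\geq0$ and every $\delta>0$,
$$\Lambda_n(\{\omega\})=c'\la^n+O(e^{\delta n}).$$
On the other hand, the $2^n$ branches of $f^n$ map disjoint pieces of $D_\xi\cap\{|z|\le\frac12\}$ onto horizontal graphs. So $\Lambda_n(\{\omega\})$ is at least a constant times $2^n$, and therefore $c'>0$.

Finally, $\Lambda_n(\{\omega\})\le\int\chi\,(f^n)^*\omega\wedge S$, and $\la^{-n}(f^n)^*\omega$ converges to a positive multiple of $T^+$. As $S$ has a continuous potential, we can pass to the limit in the wedge product. Thus $\int\chi\,T^+\wedge S>0$.
\end{proof}

\begin{lem}\label{lem:disk}
Some disk subordinate to $T^+$ has an isolated intersection with some leaf $D_\xi$, at a point of $\{|z|<\frac34\}$.
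\end{lem}

\begin{proof}
This is Dujardin's argument from \cite[\S4]{Du1}. Take a small ball in $\{|z|<\frac34\}$ that has positive mass for $T^+\wedge S$, and near which two generic linear projections give coordinates. For a generic grid $\cQ$ of cubes of size $r$ in these coordinates, there is a current $T_\cQ^+\le T^+$, uniformly laminar in each cube, such that $T^+-T^+_\cQ$ has mass $O(r^2)$ near the ball (see also \cite[\S1.3]{DDG3}).

By averaging over translations, we may choose $\cQ$ so that the concentric cubes of size $\frac9{10}r$ carry at least half of the mass of $T^+\wedge S$ in the ball. For each cube $Q$ meeting the ball, let $c_Q$ be its center. Let $\chi_Q\geq0$ be a test function on $Q$, equal to $1$ on the smaller cube, with $C^2$ norm $O(r^{-2})$. Then
$$\sum_Q\int\chi_Q\,(T^+-T^+_\cQ)\wedge S=\sum_Q\int\big(v-v(c_Q)\big)\,dd^c\chi_Q\wedge(T^+-T^+_\cQ).$$
This tends to $0$ with $r$, because $v$ is continuous. So $T^+_\cQ\wedge S\ne0$ in some cube. The wedge product of two uniformly laminar currents, one of which has a continuous potential, is the average of the isolated intersections of their leaves \cite[\S3]{Du1}. The lemma follows.
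\end{proof}

\subsection{Proof of Theorem \ref{thm:D}.}
Let $\Delta$ and $D_\xi$ be given by Lemma \ref{lem:disk}. After shrinking $\Delta$, we may assume that $\overline\Delta\subset\{|z|<\frac34\}$ and that $\overline\Delta$ meets $D_\xi$ at a single interior point. For large $k$, the range $H=H_{\xi,k}$ is so thin that it misses $\partial\Delta$.

In the coordinates $(z',w)\in\D^2$ of the corresponding branch, $\Delta\cap H$ is a nonempty closed curve contained in $\{|z'|\le\frac34\}$, so it is proper over the $w$-disk. Hence its preimage $C^+$ under the branch is a closed analytic curve in $B$, contained in $\{|z|\le\frac12\}$. The branch is a biholomorphism and $(f^k)^*T^+=\la^kT^+$, so $C^+$ is a union of disks subordinate to $T^+$.

The inverses of our two branches are branches of $f^{-1}$, with the roles of $z$ and $w$ exchanged. So the same argument gives a nonempty closed curve $C^-\subset B\cap\{|w|\le\frac12\}$ that is a union of disks subordinate to $T^-$. A vertical and a horizontal closed curve in a bidisk meet in a nonempty finite set. Therefore $T^+\geom T^-\ne0$. \qed

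\end{document}
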